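# Piecewise deterministic sampling on graphs in subquadratic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a sampler for log-concave distributions whose potential is a sum of quadratic, piecewise linear and hard-constraint terms along the edges of an arbitrary graph. Examples include unsmoothed total variation denoising posteriors, random Lipschitz functions and order polytopes. For an input of size $n$, the sampler starts from one point found by convex optimisation and reaches total variation error $\varepsilon$ in $\tilde O(n^{3/2})$ arithmetic operations. The conditioning and the accuracy enter only through logarithms. The sampler anneals a logarithmic barrier and moves with a variant of the Zig-Zag process, for which we prove a ballistic convergence rate. Each event of the process is simulated in polylogarithmic time. This rests on a result of independent interest: the inverse of every weighted graph Laplacian has an approximate square root with polylogarithmically many nonzero entries per row, computable in nearly linear time.

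## 1. Introduction

A piecewise deterministic Markov process (PDMP) follows an ordinary differential equation and jumps at random times. The Zig-Zag sampler (Bierkens et al., 2019) and the Bouncy Particle sampler (Peters and de With, 2012; Bouchard-Côté et al., 2018) use such processes for Monte Carlo computation. Their forces can be split into terms, each with its own jump mechanism, without changing the invariant distribution.

Bertazzi, Dobson and Monmarché (2025) discretised these samplers by splitting schemes. Their experiments show both the promise and the difficulty of the approach. On a particle system, splitting the forces gave iterations of linear cost. On an imaging posterior, the total variation prior had to be smoothed, which left a very ill-conditioned target, and the exact Zig-Zag process needed too many expensive events to compete. They left non-asymptotic efficiency bounds open.

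We ask whether a PDMP can provably sample such non-smooth targets without smoothing, and without paying a power of the condition number. Three obstacles must be overcome together. The dynamics must be preconditioned by a matrix that is not known in advance. Its jumps must not make it diffusive. Finally, a preconditioned jump changes the velocity of every coordinate, so that $n$ events appear to cost $n^2$ operations.

#### Main contributions of the paper

- We sample every target of the form (1) below in $\tilde O(n^{3/2})$ operations (Theorem 1). This equals the cost of a short-step interior point method with a fast Laplacian solver (Daitch and Spielman, 2008) on the corresponding optimisation problem.
- We prove that a projected Zig-Zag process converges at the square root of the convexity constant whenever its jump forces satisfy an exp-concavity condition (Theorem 4).
- We construct sparse approximate square roots of inverse Laplacians on arbitrary weighted graphs (Theorem 5). In these coordinates a preconditioned jump is a local operation.
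- We obtain a sampler for linear extensions that is subquadratic on sparse partial orders (Corollary 2).

#### Organisation of the paper

The rest of this section defines the targets and the algorithm. Section 2 states the main results. Sections 3 and 4 treat the process and the sparse coordinates, and Section 5 completes the analysis. Technical proofs are in the appendices.

#### Comparison to related works

*Comparison to PDMP based approaches.* Explicit rates for PDMP samplers were obtained by Andrieu et al. (2021) and Lu and Wang (2022). The complexity bounds of Lu and Luo (2026) and F. Chen et al. (2026) require a Lipschitz gradient and are polynomial in the condition number. Our jump is a Gaussian velocity jump of the type studied by Monmarché, Rousset and Zitt (2023). Our convergence proof combines the test functions of Dolbeault et al. (2015) with the resolvent theorem of Wei (2021), which Eberle and Lörler (2026) applied to non-reversible Markov processes.

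*Comparison to samplers for convex sets.* For a polytope whose dimension and number of facets are of order $n$, Dikin walks take $\tilde O(n^2)$ steps from a warm start (Y. Chen and Kook, 2026). Riemannian Hamiltonian Monte Carlo takes $\tilde O(n^{5/3})$ steps (Gatmiry et al., 2024). See Gu et al. (2026) for further recent work. Each step of these walks costs at least $n$ operations. General log-concave samplers use $\tilde O(n^{5/2})$ evaluations from a cold start once the target is near-isotropic (Kook and Vempala, 2026). We know of no earlier subquadratic running time that covers all targets (1).

Several of our ideas come from this literature and its neighbours. Temperature annealing in $\tilde O(\sqrt n)$ phases goes back to Kalai and Vempala (2006), and annealing with barriers to Lee and Vempala (2018) and Kook and Vempala (2024). Tuning one particle from the positions of others is the principle of ensemble samplers (Goodman and Weare, 2010).

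*Comparison to multilevel methods.* On regular meshes, coordinates like ours are given by multilevel preconditioners (Bramble et al., 1990), and multigrid Monte Carlo (Goodman and Sokal, 1989) moves in such coordinates. Diffusion wavelets (Coifman and Maggioni, 2006) are a related construction on graphs. Our construction uses stable sketches (Indyk, 2006), and its analysis uses an entropy argument in the style of Benjamini et al. (2015).

### 1.1 Main examples

Let $(\mathsf V,\mathsf E)$ be a connected graph, possibly with parallel edges. Fix a root $o$ and set $x_o=0$. For an oriented edge $e=uv$, write $\nabla_ex=x_u-x_v$. Edges to the root represent terms that depend on one coordinate. The target is

$$
\pi(dx)\propto\exp\Big(-\sum_{e\in\mathsf E}\phi_e(\nabla_ex)\Big)dx,\qquad
\phi_e(s)=\frac{q_e}{2}s^2+\max_{1\le i\le p_e}(g_{e,i}s+h_{e,i})\quad\text{for }s\in I_e. \tag{1}
$$

Here $q_e\ge0$, $p_e\ge1$, $I_e$ is an open interval, and $\phi_e=+\infty$ outside $I_e$. We assume only that the total mass is positive and finite.

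**Example 1 (total variation denoising).** The potential $\sum_u q_u(x_u-y_u)^2/2+\sum_e\lambda_e|\nabla_ex|$ has this form. The graph and the weights are arbitrary. Pixels may be unobserved ($q_u=0$), and box constraints may be added.

**Example 2 (difference constraints).** Taking $\phi_e=0$ on $I_e$ gives the uniform distribution on $\{x:\nabla_ex\in I_e\text{ for all }e\}$. This includes Lipschitz functions on a graph and order polytopes.

### 1.2 Lifting and the annealing path

Add a variable $t_e$ for each edge and write $X=(x,t)\in\mathbb R^d$. We attach affine functions $z_j(X)$, called *sites*, to the edges. They are of two kinds.

- The *walls* are $t_e-g_{e,i}\nabla_ex-h_{e,i}$, together with the signed distance from $\nabla_ex$ to each finite endpoint of $I_e$, taken positive inside $I_e$.
- The *springs* are $\sqrt{q_e}\,\nabla_ex$, for $q_e>0$.

Let $n$ be the number of sites, which is the size of the input. Let $m\le n$ be the number of walls, and put $a_j=\nabla z_j$. On the polyhedron $K$ where all walls are positive, define

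$$
\psi=\sum_et_e+\frac12\sum_{\text{springs}}z_j^2,\qquad \Phi=-\sum_{\text{walls}}\log z_j,\qquad W=\psi+\Phi .
$$

The $x$-marginal of $e^{-\psi}\mathbb 1_K$ is proportional to $\pi$. Integrability forces the $a_j$ to span $\mathbb R^d$, so $d\le n$. For $\gamma>0$ put

$$
\beta=\max(\gamma,1),\qquad\theta=\min(\gamma,1),\qquad \pi_\gamma\propto e^{-\beta\psi-\gamma\Phi}\,\mathbb 1_K .
$$

For large $\gamma$, this measure is nearly a Gaussian centred at the minimiser $X_*$ of $W$. As $\gamma\to0$ it tends to the lifted target.

For $r\in(0,\infty)^n$, let $G(r)=\sum_ja_ja_j^T/r_j^2$. Completing the square in each $t_e$ gives

$$
X^TG(r)X=\sum_e\bar w_e\,(t_e-k_e\nabla_ex)^2+\sum_ew_e\,(\nabla_ex)^2,\qquad \bar w_e>0,\quad w_e\ge0. \tag{2}
$$

The Hessian $\nabla^2W(X)$ equals $G(r)$ with $r_j=z_j(X)$ on walls and $r_j=1$ on springs.

A *$\sigma$-frame* for $G(r)$ is a matrix $Z$ with the following properties:

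- $\sigma^{-1}G(r)^{-1}\preceq ZZ^T\preceq G(r)^{-1}$;
- each vector $Z^Ta_j$ has at most $\sigma$ nonzero entries;
- $Z$ and $Z^T$ can be applied in $O(\sigma n)$ operations.

The input includes a *starting point* $X_0\in K$ at which $\nabla W^T(\nabla^2W)^{-1}\nabla W\le1/16$. Finding it is a deterministic convex optimisation problem, of the kind solved by path-following methods (Nesterov, 2004). Let $U$ be the ratio of the largest to the smallest positive weight $w_e$ in (2) for $\nabla^2W(X_0)$. For a large universal constant $C_0$, set

$$
\ell=\lceil C_0\log(nU/\varepsilon)\rceil,\qquad B=2\ell+4,\qquad\delta=e^{-2\ell}.
$$

### 1.3 The projected Zig-Zag process

Let $V$ be a potential, let $\nu_1,\dots,\nu_n$ be vectors of length at most one, and let $\chi_1,\dots,\chi_n$ be functions of the position $\xi$. We think of $\chi_j\nu_j$ as a part of the force that is handled by jumps. The remainder $\mathsf b=\nabla V-\sum_j\chi_j\nu_j$ is handled by the flow. The generator is

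$$
\mathcal Lg=v\cdot\nabla_\xi g-\mathsf b\cdot\nabla_vg+\sum_j\mathbb E_\eta\Big[(\chi_j\omega_j)_+\big(g(\xi,v-2\omega_j\nu_j)-g(\xi,v)\big)\Big]+\lambda_r(\Pi g-g). \tag{3}
$$

Here $\eta\sim N(0,1)$, $\omega_j=\nu_j\cdot v+\sqrt{1-|\nu_j|^2}\,\eta$, and $\Pi$ averages $v$ over $N(0,I)$. If the $\nu_j$ form an orthonormal basis and $\mathsf b=0$, this is the Zig-Zag process with Gaussian velocities and refreshment rate $\lambda_r$.

### 1.4 The algorithm

A *move* at level $\gamma$ is tuned by a vector $c$ of estimates of the site means. Put $\alpha=\beta^{-1/2}$ and define

$$
r_j=\begin{cases}\alpha c_j&\text{(walls)}\\ \alpha&\text{(springs)}\end{cases}
\qquad y_j=\frac{z_j-c_j}{r_j},\qquad
\zeta_j=\begin{cases}1+\alpha y_j=z_j/c_j&\text{(walls)}\\ 1&\text{(springs).}\end{cases}
$$

The site potentials are $F_j(y)=y^2/2$ for springs and

$$
F_j(y)=\gamma\,(\alpha y-\log\zeta)+\log(1+\delta/\zeta),\qquad\zeta=1+\alpha y,
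$$

for walls. The last term keeps the process from approaching a wall too closely. For an explicit vector $f$ and up to a constant,

$$
V:=\beta\psi+\gamma\Phi+\sum_{\text{walls}}\log(1+\delta/\zeta_j)=f\cdot X+\sum_jF_j(y_j). \tag{4}
$$

Given a $\sigma$-frame $Z$ for $G(r)$, we displace $X$ by $Z\xi$ and use (3) with

$$
\nu_j=Z^Ta_j/r_j,\qquad\chi_j=F_j'(y_j),\qquad\mathsf b=Z^Tf,\qquad\lambda_r=\frac{\sqrt{\theta/\sigma}}{1+B},\qquad T=\frac{50B^2\ell}{\lambda_r}.
$$

The flow consists of parabolas, and $\dot y_j=\nu_j\cdot v$.

> **Algorithm 1 (one move).** Start from $\xi=0$ and $v\sim N(0,I)$, and visit every site at time $0$.
>
> 1. At a visit to site $j$, read the current value $\zeta^0$ of $\zeta_j$ and draw $\tau\sim\mathrm{Exp}(8B^2/\zeta^0)$. Schedule the next visit to $j$ after time $\min\{\tau,\zeta^0/(2B)\}$.
> 2. If the minimum was $\tau$, that next visit begins with a proposal. Draw $\eta\sim N(0,1)$. If $|\eta|\le B$, set $v\leftarrow v-2\omega_j\nu_j$ with probability $\min\{1,\zeta^0(\chi_j\omega_j)_+/(8B^2)\}$.
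> 3. Independently, at rate $\lambda_r$, redraw $v$ from $N(0,I)$.
> 4. At time $T$, return $X+Z\xi$.

Each coordinate of $(\xi,v)$ is stored together with the time of its last update, and is advanced along its parabola only when it is read. Visits are kept in a priority queue. A visit therefore costs $O(\sigma+\log n)$ operations, and a jump does not reschedule any other site.

The levels $\gamma_0>\gamma_1>\dots>\gamma_J$ are as follows. The first is the smallest power of two that is at least $4(10\sqrt{n\ell})^6e^{2\ell}$. The last is the largest power of two that is at most $1/(2n\ell)$. Each dyadic interval $[\gamma,2\gamma]$ between them is cut into $\lceil10\sqrt{n\ell\min(\gamma,1)}\rceil$ equal steps.

> **Algorithm 2 (the sampler).**
>
> 1. Refine $X_0$ by $O(\ell)$ Newton steps. Draw two groups of $25(\ell+1)^2$ independent particles from $N\big(X_0,(\gamma_0\nabla^2W(X_0))^{-1}\big)$.
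> 2. For $k=1,\dots,J$, and for each group in turn: let $c$ be the average of $(z_j)_j$ over the other group, compute a frame for $G(r)$, and apply Algorithm 1 at level $\gamma_k$ to every particle of the group.
> 3. Let $c$ be the average over the first group. Accept each particle of the second group with probability $\min\{1,e^{-1}\prod_{\text{walls}}(c_j/z_j)^{\gamma_J}\}$. Return the $x$-part of the first accepted particle.

The algorithm stops and returns an arbitrary point if an instruction cannot be executed, or if the work exceeds a budget fixed in Section 5.

## 2. Complexity of the sampler

### 2.1 Main results

We count exact operations on real numbers, including elementary functions and uniform or Gaussian draws.

**Theorem 1.** *Let $\pi$ be any distribution of the form (1), and let $\varepsilon\in(0,1/2)$. Given a starting point, Algorithm 2 returns a sample within total variation distance $\varepsilon$ of $\pi$, using*

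$$
n^{3/2}\,\log^{O(1)}(nU/\varepsilon)
$$

*operations in expectation. The implied constants are universal.*

For Example 1 on a pixel grid, the cost is the number of pixels to the power $3/2$, up to logarithms, for every noise level and every regularisation weight.

**Corollary 2.** *Let a partial order on $N$ elements be generated by $M$ given relations. A linear extension within total variation distance $\varepsilon$ of uniform can be sampled in $(N+M)^{3/2}\log^{O(1)}(N/\varepsilon)$ expected operations.*

*Proof.* Sorting the coordinates of a uniform point of the order polytope in $(0,1)^N$ gives a uniform linear extension. A topological sort gives a point of this polytope with all slacks at least $1/(N+1)$. At the analytic centre, the slacks are then at least $1/(n(N+1))$, so $U$ is polynomial in $n=O(N+M)$. Path-following reaches a starting point in $O(\sqrt n\log n)$ Newton steps, each a Laplacian system (Nesterov, 2004; Daitch and Spielman, 2008). ∎

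For $M\ll N^{4/3}$, this improves on the $O(N^2\log N)$ bound of Wang (2026).

We do not claim that the exponent $3/2$ is optimal. We do not analyse finite precision, and the logarithmic powers are large. Likelihoods involving a blur operator are not of the form (1).

### 2.2 Proof strategy

For $\gamma\le1$, the barrier makes $\pi_\gamma$ about $\gamma$-strongly log-concave in the metric given by the mean slacks. The process is ballistic, so a move needs time about $\gamma^{-1/2}$. Halving $\gamma$ needs about $\sqrt{\gamma n}$ moves. The product is $\sqrt n$, and the same total holds for $\gamma\ge1$.

In one unit of time, each site is visited polylogarithmically often. A frame makes each visit cost polylogarithmic time. Finally, a group is always tuned from the other group, so the tuning introduces no bias.

## 3. Convergence of the projected Zig-Zag process

Let $\mu\propto e^{-V(\xi)-|v|^2/2}$ and $\Theta(\xi,v)=(\xi,-v)$. Let $P_t$ be the semigroup of (3).

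**Lemma 3.** *Let $V$ be $C^1$ on an open convex set and tend to infinity at its boundary. Suppose that $e^{-V}$ is integrable, that the $\chi_j$ are continuous and $\mu$-integrable, and that $\mathsf b$ is Lipschitz. Then the process started from $\mu$ does not explode, $\mu$ is invariant, and $P_t^*=\Theta P_t\Theta$ in $L^2(\mu)$.*

**Theorem 4.** *Let $V\in C^2(\mathbb R^d)$ have bounded Hessian, and let the $\chi_j$ be bounded and Lipschitz. Suppose that, for some $\Lambda\ge1$,*

$$
\nabla^2V\succeq\lambda_r^2I,\qquad\sum_j\nu_j\nu_j^T\preceq I,\qquad\sum_j\chi_j^2\,\nu_j\nu_j^T\preceq\Lambda\nabla^2V .
$$

*Then $\|P_tg\|\le5\,e^{-\lambda_rt/(25\Lambda)}\|g\|$ for every $g\in L^2(\mu)$ with mean zero.*

Both proofs are in Appendix A. The rate depends neither on the dimension nor on the largest curvature. For a potential of the form (4), the last hypothesis follows from $(F_j')^2\le\Lambda F_j''$, which is the characteristic property of a logarithmic barrier.

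## 4. Sparse frames for graph Laplacians

**Theorem 5.** *Let $\mathsf L$ be the Laplacian of a connected graph with at most $n$ vertices and $n$ edges, whose weights differ by a factor at most $U$. Let $\ell\ge C\log(nU)$. In $n\ell^{O(1)}$ operations one can compute a matrix $Z_0$, with rows indexed by the vertices, such that for some $\sigma=O(\ell^{10})$:*

1. *every row has at most $\sigma$ nonzero entries;*
2. *$|Z_0^Tb|^2\le b^T\mathsf L^+b$ for all $b\perp\mathbf 1$;*
3. *with probability at least $1-e^{-\ell}$, $|Z_0^Tb|^2\ge\sigma^{-1}b^T\mathsf L^+b$ for all $b\perp\mathbf 1$.*

The construction is short. Rescale so that the largest weighted degree is $1/2$. The nonzero eigenvalues then lie in $[1/\kappa,1]$, where $\kappa=2n^3U$. Write $\mathcal E(\varphi)=\varphi^T\mathsf L\varphi$. For a sign pattern $\mathsf s\in\{\pm1\}^\ell$ and $h\in\mathbb R^\ell$, put

$$
\eta_{\mathsf s}(h)=\big(\min_l\mathsf s_lh_l\big)_+\big/\,|h| .
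$$

> **Algorithm 3 (frame).** For each power of two $t\in[1,2\kappa]$, repeat $\ell^9$ times:
>
> 1. At each vertex $z$, draw $\Xi_z=g_z/|g_z'|$, with independent $g_z\sim N(0,I_\ell)$ and $g_z'\sim N(0,1)$.
> 2. Solve $(I+t\mathsf L)h=\Xi$ to precision $e^{-O(\ell)}$. This gives a vector $h_u\in\mathbb R^\ell$ at each vertex $u$.
> 3. For each sign pattern $\mathsf s$ that occurs, let $\varphi_{\mathsf s}(u)=\eta_{\mathsf s}(h_u)$. If $\mathcal E(\varphi_{\mathsf s})>0$, add the column $\varphi_{\mathsf s}/\sqrt{\mathcal E(\varphi_{\mathsf s})}$.
>
> Finally divide all columns by $\sqrt{2M}$, where $M$ is the total number of repetitions.

The functions produced by one repetition have disjoint supports, which gives the sparsity. The systems are solved in nearly linear time (Spielman and Teng, 2014). The rest of the proof is in Appendix B.

To obtain a frame for $G(r)$, apply Theorem 5 to the positive weights $w_e$ in (2). These form a connected graph because $G(r)$ is positive definite. Then set

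$$
x_u=(Z_0\xi)_u-(Z_0\xi)_o,\qquad t_e=k_e\nabla_ex+\xi_e/\sqrt{\bar w_e},
$$

with one new coordinate $\xi_e$ per edge. Since (2) is block diagonal in the variables $x$ and $t_e-k_e\nabla_ex$, this defines a $(2\sigma+1)$-frame. From now on, $\sigma=O(\ell^{10})$ denotes this parameter.

## 5. Analysis of the annealing

Call a quantity *negligible* if it is at most $(n\ell)^Ce^{-\ell}$, with $C$ independent of $C_0$. Let $\bar z_j$ be the mean of $z_j$ under $\pi_\gamma$. Put $\bar r_j=\alpha\bar z_j$ for walls and $\bar r_j=\alpha$ for springs. The proofs of the next four statements are in Appendix C.

**Lemma 6.** *Under $\pi_\gamma$, the following hold.*

(a) *Each $z_j$ has standard deviation at most $\bar r_j$.*

(b) *For a wall and a convex function $\varphi$ on $(0,\infty)$, $\mathbb E\varphi(z_j)\le\mathbb E\varphi(\bar z_jE)$, where $E\sim\mathrm{Exp}(1)$.*

(c) *For a wall, $\theta/(3n)\le\bar z_j/z_j(X_*)\le3n$.*

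**Lemma 7.** *For each $k\ge1$, $\chi^2(\pi_{\gamma_{k-1}}\,|\,\pi_{\gamma_k})\le1/100$. Moreover $d\pi_{\gamma_{k-1}}/d\pi_{\gamma_k}\le e^2$ outside a set of $\pi_{\gamma_{k-1}}$-measure at most $e^{-\ell}$.*

Say that $c$ is *admissible* at level $\gamma$ if $|c_j-\bar z_j|\le\bar r_j/2$ for all $j$.

**Proposition 8.** *Run Algorithm 1 at level $\gamma_k$, with an admissible $c$ and a $\sigma$-frame, from a point with law $\pi_{\gamma_{k-1}}$. The run can be coupled with a sample $X'\sim\pi_{\gamma_k}$ and a failure time so that:*

- *failure has negligible probability;*
- *the output equals $X'$ if there is no failure;*
- *the expected work before failure or termination is at most $n\ell^{O(1)}\theta^{-1/2}$.*

**Lemma 9.** (a) *Step 1 of Algorithm 2 takes $n\ell^{O(1)}$ operations, and the joint law of its particles is within negligible distance of that of independent samples from $\pi_{\gamma_0}$.*

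(b) *Suppose that $c$ is admissible at level $\gamma_J$, and that the second group consists of independent samples from $\pi_{\gamma_J}$. Then the output of step 3 is within negligible distance of $\pi$.*

We also use a tail bound of Lovász and Vempala (2007, Lemma 5.7). If $Y$ is a real log-concave variable with standard deviation at most $s$, then

$$
\mathbb P(|Y-\mathbb EY|>as)\le e^{1-a},\qquad a>1. \tag{5}
$$

**Proof of Theorem 1.** We couple the particles with independent exact samples from their current levels, so that the two systems agree until a failure occurs. Lemma 9(a) starts the induction.

Suppose that one group is about to move to level $\gamma_k$. The exact samples of the other group are at level $\gamma_{k-1}$ or $\gamma_k$. Their average of $z_j$ is log-concave. By Lemma 6(a) and (5), it is within $\bar r_j/5$ of its mean except with probability $e^{-\ell}$, where $\bar r_j$ refers to their own level.

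By Lemma 7 and the Cauchy–Schwarz inequality, the means of $z_j$ at the two levels differ by at most $\bar r_j/10$, with $\bar r_j$ now taken at level $\gamma_k$. In particular, $\bar r_j$ at level $\gamma_{k-1}$ is at most $1.1$ times its value at level $\gamma_k$. So $c$ is admissible except with negligible probability.

For admissible $c$, Lemma 6(c) and $\theta\ge1/(4n\ell)$ show that each wall has $c_j$ within a factor $(n\ell)^{O(1)}$ of $z_j(X_*)$. By self-concordance, $z_j(X_*)$ is within a factor two of $z_j(X_0)$. Thus the positive weights in (2) differ by a factor at most $U(n\ell)^{O(1)}$, and Theorem 5 supplies a frame except with negligible probability. We declare a failure in the exceptional cases.

Now condition on the other group and on the frame. The exact samples of the moving group remain independent with law $\pi_{\gamma_{k-1}}$. Proposition 8 couples their outputs with independent samples from $\pi_{\gamma_k}$. The conditional law of these new samples does not depend on the conditioning, so they are independent of the other group. If $c$ or the frame was bad, draw them afresh. This completes the induction, and Lemma 9(b) handles the last step.

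There are $O(\ell)$ dyadic intervals. Each contains $\lceil10\sqrt{n\ell\theta}\rceil$ levels, and each level costs $n\ell^{O(1)}\theta^{-1/2}$, including the frames. Since $\theta\ge1/(4n\ell)$, the expected work before failure is at most $\mathcal C=n^{3/2}\ell^{O(1)}$. The total probability of failure and the error of the last step are negligible, so their sum is at most $\varepsilon/2$ when $C_0$ is large.

Set the budget to $2\mathcal C/\varepsilon$. By Markov's inequality, this adds at most $\varepsilon/2$ to the error. The expected work is at most $\mathcal C+(\varepsilon/2)(2\mathcal C/\varepsilon)=2\mathcal C$. ∎

## Appendix A. Proofs of Section 3

### A.1 Proof of Lemma 3

Let $\mathcal J$ be the jump kernel of (3), including rates and refreshments, and let $\lambda=\mathcal J1$ be the total rate. Put $\mathcal H=V+|v|^2/2$. Since $a_+-(-a)_+=a$ and $\eta$ is symmetric,

$$
\lambda-\lambda\circ\Theta=\sum_j\chi_j\,\nu_j\cdot v .
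$$

The right-hand side is the derivative of $\mathcal H$ along the flow. The flow preserves Lebesgue measure and is reversed by $\Theta$. A change of variables therefore shows that the flow killed at rate $\lambda$ has a semigroup $Q_t$ with $Q_t^*=\Theta Q_t\Theta$.

The jump at site $j$ is the first component of the reflection of $(v,\eta)$ along the unit vector $(\nu_j,\sqrt{1-|\nu_j|^2})$. This reflection preserves the Gaussian measure and changes the sign of $\omega_j$. Hence $\mathcal J^*=\Theta\mathcal J\Theta$.

Expand the minimal semigroup according to the number of jumps. Each term is an integral of products $Q\mathcal JQ\cdots\mathcal JQ$, so $P_t^*=\Theta P_t\Theta$. Since $P_t1\le1$, it follows that $\mu P_t\le\mu$. The expected number of jumps before time $t$ is then at most $t\mu(\lambda)<\infty$.

Along the flow, $\lambda\ge\frac d{dt}\mathcal H$, so a jump occurs before the boundary is reached. Thus $P_t1=1$ almost everywhere, and $\mu$ is invariant. ∎

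### A.2 Proof of Theorem 4

Wei (2021, Theorem 1.3) proves the following. A contraction semigroup on a Hilbert space, with generator $\mathcal L$, has norm at most $5e^{-t\Psi}$ at time $t$, where

$$
\Psi=\inf\{\|(\mathcal L-i\tau)g\|:\ g\in D(\mathcal L),\ \|g\|=1,\ \tau\in\mathbb R\}.
$$

We apply this on the complex functions of mean zero. Fix $g$ and $\tau$, and put

$$
h=(\mathcal L-i\tau)g,\qquad\epsilon=\|h\|/\lambda_r,\qquad g_0=\Pi g,\qquad g_1=g-g_0,\qquad a=\|g_1\|.
$$

The process without refreshment also preserves $\mu$, so its generator is dissipative. Therefore $\lambda_ra^2\le-\mathrm{Re}\langle\mathcal Lg,g\rangle\le\|h\|$, that is, $a^2\le\epsilon$.

Let $u(\xi)$ be the mean-zero solution of $Au=g_0$, where $A=-\Delta+\nabla V\cdot\nabla$. The Poincaré inequality and Bochner's formula give

$$
\lambda_r^2\|u\|\le\lambda_r\|\nabla u\|\le\|g_0\|,\qquad
\|\nabla^2u\|^2+\mathbb E\,\nabla^2V(\nabla u,\nabla\bar u)\le\|g_0\|^2. \tag{6}
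$$

We test against $u$ and $\varphi=v\cdot\nabla u$. For $u\in C_c^\infty$, Dynkin's formula shows that both belong to the domain of $\mathcal L^*=\Theta\mathcal L\Theta$. The identities below extend to our $u$, because $C_c^\infty$ is a core for $A$ and all their terms are continuous in its graph norm.

First, $\mathcal L^*u=-\varphi$. Since $\langle g,u\rangle=\|\nabla u\|^2$ and $\Pi\varphi=0$,

$$
\langle h,u\rangle+i\tau\|\nabla u\|^2=-\langle g_1,\varphi\rangle .
$$

Using $\|\varphi\|=\|\nabla u\|$ and (6), we get

$$
|\tau|\,\|\nabla u\|\le\epsilon+a. \tag{7}
$$

Second,

$$
\mathcal L^*\varphi=-v^T\nabla^2u\,v+\mathsf b\cdot\nabla u-\lambda_r\varphi+\sum_j(\nu_j\cdot\nabla u)\,\mathbb E_\eta\big[-2\omega_j(-\chi_j\omega_j)_+\big].
$$

To handle the sum, take independent standard Gaussians $w_1,\dots,w_n$ and $w'\sim N(0,I)$. Represent the velocity as

$$
v=\sum_jw_j\nu_j+\Big(I-\sum_j\nu_j\nu_j^T\Big)^{1/2}w' .
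$$

Given $v$, the variable $w_j$ has the law of $\omega_j$. So the sum above is the conditional expectation, given $v$, of $\sum_j(\nu_j\cdot\nabla u)Y_j$, where $Y_j=-2w_j(-\chi_jw_j)_+$. For fixed $\xi$, the $Y_j$ are independent, with mean $\chi_j$ and variance $5\chi_j^2$.

Also, $v^T\nabla^2u\,v$ has mean $\Delta u$ and variance $2|\nabla^2u|^2$ in $v$. The means add up to $Au$. Hence $\mathcal L^*\varphi=g_0-\lambda_r\varphi+\mathcal R$, where $\Pi\mathcal R=0$ and, by (6),

$$
\|\mathcal R\|\le\sqrt2\,\|\nabla^2u\|+\Big(5\,\mathbb E\sum_j\chi_j^2|\nu_j\cdot\nabla u|^2\Big)^{1/2}\le\sqrt{2+5\Lambda}.
$$

Pairing with $g$ gives

$$
\|g_0\|^2=\langle h,\varphi\rangle+(i\tau+\lambda_r)\langle g_1,\varphi\rangle-\langle g_1,\mathcal R\rangle .
$$

By (6), (7) and $a\le\min(1,\sqrt\epsilon)$,

$$
1=\|g_0\|^2+a^2\le\epsilon+a(\epsilon+a)+a\big(1+\sqrt{2+5\Lambda}\big)+a^2\le4\epsilon+4\sqrt{\Lambda\epsilon}.
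$$

This is impossible if $\epsilon\le1/(25\Lambda)$. Therefore $\Psi\ge\lambda_r/(25\Lambda)$. ∎

## Appendix B. Proof of Theorem 5

Notation in this appendix is local, and $c,C$ are positive universal constants. For one repetition of Algorithm 3, let

$$
S(b)=\sum_{\mathsf s}\frac{\langle b,\varphi_{\mathsf s}\rangle^2}{\mathcal E(\varphi_{\mathsf s})},\qquad b\perp\mathbf 1 .
$$

### B.1 The upper bound

At most two of the $\varphi_{\mathsf s}$ vary along a given edge. So $y=\sum c_{\mathsf s}\varphi_{\mathsf s}$ satisfies $\mathcal E(y)\le2\sum c_{\mathsf s}^2\mathcal E(\varphi_{\mathsf s})$. Taking $c_{\mathsf s}=\langle b,\varphi_{\mathsf s}\rangle/\mathcal E(\varphi_{\mathsf s})$ gives

$$
S(b)=\langle b,y\rangle\le\big(2S(b)\,b^T\mathsf L^+b\big)^{1/2}.
$$

Hence $S(b)\le2b^T\mathsf L^+b$, which proves item 2.

### B.2 Two estimates on the resolvent

The matrix $R=(I+t\mathsf L)^{-1}$ is symmetric and stochastic, with positive entries. Let $R_u$ be its row $u$, and let $H_u\le\log n$ be the entropy of that row. Put

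$$
\Delta_{uv}(z)=\frac{(R_{uz}-R_{vz})^2}{R_{uz}+R_{vz}} .
$$

We claim that for every vertex $z$, with sums over ordered pairs,

$$
\sum_{u,v}w_{uv}\Delta_{uv}(z)\le\frac{\log n}t,\qquad
\sum_{u,v}w_{uv}R_{uz}\sum_{z'}\Delta_{uv}(z')\le\frac{2\log n}t. \tag{8}
$$

For the first, use $(p-q)^2/(p+q)\le\frac12(p-q)\log(p/q)$ and

$$
t\,\langle\mathsf LR_z,\log R_z\rangle=\langle\mathbf 1_z-R_z,\log R_z\rangle\le H_z .
$$

For the second, let $d_u=\sum_vw_{uv}$. Then $(1+td_u)R_u=\mathbf 1_u+t\sum_vw_{uv}R_v$. Pairing this with $-\log R_u$ gives

$$
(1+td_u)H_u\ge t\sum_vw_{uv}\big(H_v+\mathrm{KL}(R_v|R_u)\big).
$$

That is, $t\sum_vw_{uv}\mathrm{KL}(R_v|R_u)\le((I+t\mathsf L)H)_u$. Multiply by $R_{uz}$ and sum over $u$. The right-hand side becomes $H_z$. Conclude with $\sum_{z'}\Delta_{uv}(z')\le2\,\mathrm{KL}(R_v|R_u)$.

### B.3 A Poisson representation

Let $(z_i,r_i)$ be a Poisson process whose intensity is the counting measure on the vertices times $dr/r^2$ on $(0,\infty)$. Attach independent marks $g_i\sim N(0,I_\ell)$.

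The sum $\sum_{i:z_i=z}r_i^2$ has Laplace transform $e^{-c\sqrt\lambda}$, so it is distributed as a constant times $1/|g_z'|^2$. The functions $\eta_{\mathsf s}$ ignore a common scale factor. We may therefore represent the exact solution in step 2 as

$$
h_u=\sum_iR_{uz_i}r_ig_i .
$$

Fix $u$ and set $s_i=R_{uz_i}r_i$. The points $(z_i,s_i)$ have intensity $R_u\otimes ds/s^2$. Thus the sizes $s_i$ form a Poisson process **whose law does not depend on $u$**, and the labels $z_i$ are independent of the sizes and i.i.d. with law $R_u$.

Put $p_i=s_i^2/\sum_js_j^2$, and let $*$ be the index of the largest size. Call $i$ *dominant at $u$* if $p_i>1/2$. Let $\mathcal I$ be the set of indices that are dominant somewhere. It has at most $n$ elements and does not depend on the marks.

For $i\in\mathcal I$, let $\varphi_i(u)=\eta_{\mathrm{sgn}\,g_i}(h_u)$, and let $\tilde\varphi_i$ be the same function computed from the approximate solution. Let $\mathcal G$ be the event that:

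- the patterns $\mathrm{sgn}\,g_i$, $i\in\mathcal I$, are distinct;
- each $\varphi_i$ vanishes at all vertices where $i$ is not dominant;
- $\|\tilde\varphi_i-\varphi_i\|_\infty\le e^{-\ell}$ for all $i\in\mathcal I$.

If $p_i\le1/2$, corresponding coordinates of $g_i$ and $h_u$ have correlation at most $1/\sqrt2$. Their signs agree with probability at most $3/4$, independently over the $\ell$ coordinates.

Each $\eta_{\mathsf s}$ is a $1$-Lipschitz function of $\hat h=h/|h|$. The third condition therefore holds if the solver succeeds at precision $e^{-C\ell}$, all $|\Xi_z|\le e^\ell$, and all $|h_u|\ge e^{-\ell}$. Altogether,

$$
\mathbb P(\mathcal G^c)\le Cn^2(3/4)^\ell .
$$

### B.4 A random test function

For a vector $f$ indexed by the vertices, define

$$
y(u)=f_{z_*}\,\eta_{\mathrm{sgn}\,g_*}(h_u)\,\mathbb 1\{p_*>1/2\},
$$

where $*$ and $p_*$ refer to $u$. On $\mathcal G$ we have $y=\sum_{i\in\mathcal I}f_{z_i}\varphi_i$.

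*Its mean.* Since $h_u=\sum_is_ig_i$ is independent of the labels,

$$
\mathbb E\,y=\mathsf c\,Rf,\qquad \mathsf c=\mathbb E\big[\eta_{\mathrm{sgn}\,g_*}(h_u)\mathbb 1\{p_*>1/2\}\big], \tag{9}
$$

and $\mathsf c$ depends only on $\ell$.

With probability at least $c\ell^{-3/2}$, we have $s_*\ge24\ell^{3/2}$ and $\sum_{j\ne*}s_j^2\le2$. Given this, with probability at least $c$, all coordinates of $g_*$ exceed $1/(2\ell)$ in absolute value, $|g_*|\le4\sqrt\ell$, and $|h_u-s_*g_*|\le6\sqrt\ell$. In that case $\eta_{\mathrm{sgn}\,g_*}(h_u)\ge\ell^{-3/2}/20$. Hence $\mathsf c\ge c\ell^{-3}$.

*Its energy.* On $\mathcal G$, the function $\varphi_i$ can vary along an edge only if $i$ is dominant at one of its endpoints. So

$$
\sum_{i\in\mathcal I}f_{z_i}^2\,\mathcal E(\varphi_i)\le\sum_{u,v}w_{uv}\,f_{z_*}^2\,|\hat h_u-\hat h_v|^2, \tag{10}
$$

where $*$ refers to $u$ in each term.

Fix $u,v$ and put $\rho_z=|R_{vz}/R_{uz}-1|$. Given the Poisson points, $h_u$ and $h_v-h_u$ are isotropic Gaussian vectors. The ratio of their variances is $D^2=\sum_jp_j\rho_{z_j}^2$. We have $|\hat h_u-\hat h_v|\le2\min\{1,|h_v-h_u|/|h_u|\}$. For $\ell\ge5$, the Cauchy–Schwarz inequality then bounds the conditional expectation of $|\hat h_u-\hat h_v|^2$ by

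$$
C\min(1,D^2)\le C\min(1,\rho_{z_*}^2)+C\sum_{j\ne*}\min(1,p_j\rho_{z_j}^2).
$$

For a constant $a\ge0$,

$$
\mathbb E\sum_{j\ne*}\min(1,p_ja^2)\le\min(a^2,2a).
$$

The first bound follows from $\sum_jp_j=1$. For the second, use $p_j\le s_j^2/s_*^2$. Given $s_*$, the other sizes are Poisson on $(0,s_*)$, and

$$
\int_0^{s_*}\min(1,a^2s^2/s_*^2)\,\frac{ds}{s^2}\le\frac{2a}{s_*},\qquad\mathbb E\frac1{s_*}=1 .
$$

Finally, $R_{uz}\min(\rho_z^2,2\rho_z)\le4\Delta_{uv}(z)$, as one checks separately for $\rho_z\le2$ and $\rho_z>2$. The independence of the labels now gives

$$
\mathbb E\big[f_{z_*}^2|\hat h_u-\hat h_v|^2\big]\le C\sum_zf_z^2\Big(\Delta_{uv}(z)+R_{uz}\sum_{z'}\Delta_{uv}(z')\Big).
$$

By (8), the right-hand side of (10) has expectation at most $C\ell\,|f|^2/t$.

### B.5 Conclusion

For any $\varphi$ with $\mathcal E(\varphi)>0$ and any real $a$, we have $\langle b,\varphi\rangle^2/\mathcal E(\varphi)\ge2a\langle b,\varphi\rangle-a^2\mathcal E(\varphi)$. If $\mathcal E(\varphi)=0$, the right-hand side is zero. Therefore, on $\mathcal G$,

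$$
S(b)\ge2\sum_{i\in\mathcal I}f_{z_i}\langle b,\tilde\varphi_i\rangle-\sum_{i\in\mathcal I}f_{z_i}^2\,\mathcal E(\tilde\varphi_i).
$$

Take expectations, using $S\ge0$ off $\mathcal G$. We use $|y|\le\sqrt n\,|f|$ and $\mathcal E(\tilde\varphi_i)\le2\mathcal E(\varphi_i)+2ne^{-2\ell}$. Since $\ell\ge C\log(nU)$, (9) and (10) give

$$
\mathbb E\,S(b)\ge2\mathsf c\,\langle Rb,f\rangle-\frac{C\ell}t|f|^2-Cn^3(3/4)^\ell\,|b|\,|f| .
$$

Choose $f=\mathsf c\,t\,Rb/(2C\ell)$. Because $|Rb|\ge|b|/(1+2\kappa)$, the last term is at most half of the first. We obtain

$$
\mathbb E\,S(b)\ge c\,\ell^{-7}\,t\,|Rb|^2 .
$$

For each nonzero eigenvalue $\lambda$ of $\mathsf L$, one of the scales satisfies $t\in[1/\lambda,2/\lambda)$, and then $t/(1+t\lambda)^2\ge1/(9\lambda)$. So the sum of $\mathbb ES(b)$ over all repetitions is at least $c\ell^2\,b^T\mathsf L^+b$.

The repetitions are independent, and each contributes a nonnegative form bounded by $2b^T\mathsf L^+b$. By the matrix Chernoff bound (Tropp, 2012), their sum is at least $c\ell^2\,b^T\mathsf L^+b/2$ for all $b\perp\mathbf 1$, except with probability $ne^{-c\ell^2/16}\le e^{-\ell}$. Since $M=O(\ell^{10})$, item 3 follows. ∎

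## Appendix C. Proofs of Section 5

### C.1 Proof of Lemma 6

By Prékopa's theorem, a wall has density $p(z)=z^a\rho(z)$ on $(0,\infty)$ with $\rho$ log-concave, both for $a=\gamma$ and for $a=0$. Let $q$ be the Gamma density with shape $a+1$ and the same mean.

Since $\log(p/q)$ is concave, $\{p>q\}$ is an interval. If $p\ne q$, equality of mass and mean forces its endpoints to lie in $(0,\infty)$. Subtracting from a convex $\varphi$ its affine interpolation at these endpoints shows that $\int\varphi\,(p-q)\le0$.

The case $a=0$ is (b). The case $a=\gamma$ gives $\mathrm{Var}\,z_j\le\bar z_j^2/(1+\gamma)\le\bar r_j^2$. A spring has a $\beta$-strongly log-concave marginal, so its variance is at most $1/\beta$. This proves (a).

For (c), write $z_j^*=z_j(X_*)$. Integration by parts gives $\mathbb E[(\beta\nabla\psi+\gamma\nabla\Phi)\cdot(X-X_*)]=d$. By convexity of $\psi$ and $\nabla W(X_*)=0$,

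$$
\nabla\psi\cdot(X-X_*)\ge\sum_{\text{walls}}\Big(\frac{z_j}{z_j^*}-1\Big),\qquad
\nabla\Phi\cdot(X-X_*)=\sum_{\text{walls}}\Big(\frac{z_j^*}{z_j}-1\Big).
$$

With Jensen's inequality, $\beta\sum\bar z_j/z_j^*+\gamma\sum z_j^*/\bar z_j\le d+(\beta+\gamma)m\le3n\beta$. ∎

### C.2 Proof of Lemma 7

If $\gamma_k\ge1$, let $\mathcal A(u)=\log\int_Ke^{-uW}$. The varentropy bound for log-concave densities (Fradelizi et al., 2016) gives $\mathcal A''(u)\le d/u^2$.

Otherwise, let $\mathcal A(u)=\log\int_Ke^{-\psi-u\Phi}$. Since $\nabla\Phi\nabla\Phi^T\preceq m\nabla^2\Phi$, the Brascamp–Lieb inequality gives $\mathcal A''(u)\le m/u$.

In both cases, the step $s=\gamma_{k-1}-\gamma_k$ satisfies $s^2\sup_{u\ge\gamma_k}\mathcal A''(u)\le1/(100\ell)$. Let $\rho=d\pi_{\gamma_{k-1}}/d\pi_{\gamma_k}$. For $q\ge1$,

$$
\log\mathbb E_{\pi_{\gamma_k}}\rho^q=\mathcal A(\gamma_k+qs)-q\mathcal A(\gamma_k+s)+(q-1)\mathcal A(\gamma_k)\le\frac{q(q-1)}{200\,\ell}.
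$$

Take $q=2$ for the first claim. For the second, take $q=\ell+1$ and use Markov's inequality. ∎

### C.3 Proof of Proposition 8

All $\nu_j$ and $Z^Tf$ lie in the range of $Z^T$. The projection of $(\xi,v)$ onto this $d$-dimensional space is autonomous and determines $X$. We work on this space, where $\sigma^{-1}I\preceq\sum_j\nu_j\nu_j^T\preceq I$. Write $\gamma=\gamma_k$, and let $\pi^\delta\propto e^{-V}$ with $V$ as in (4).

**Step 1: the modified target.** We have $\pi^\delta\propto\Omega\,\pi_\gamma$, where $\Omega=\prod_{\text{walls}}\zeta_j/(\zeta_j+\delta)\le1$. Admissibility gives $\mathbb E_{\pi_\gamma}\zeta_j\in[2/3,2]$. Lemma 6(b) then gives $\mathbb E_{\pi_\gamma}(\zeta_j+\delta)^{-1}\le C\ell$.

So $1-\mathbb E_{\pi_\gamma}\Omega\le Cn\ell\delta$. Consequently $\pi^\delta$ is within negligible distance of $\pi_\gamma$, and

$$
\pi^\delta\le2\pi_\gamma,\qquad\mathbb E_{\pi^\delta}\,\zeta_j^{-1}\le C\ell. \tag{11}
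$$

Remove from $\pi_{\gamma_{k-1}}$ the exceptional set of Lemma 7 and the set $\{\Omega<1/2\}$. The removed mass is negligible, and we declare a failure on it. What remains is at most $2e^2\pi^\delta$. It thus suffices to bound failure probabilities and expected work for a start from $\mu=\pi^\delta\otimes N(0,I)$.

**Step 2: the site potentials.** For a wall,

$$
F'=\frac{\theta y}{\zeta}-\frac{\alpha\delta}{\zeta(\zeta+\delta)},\qquad
F''=\frac\theta{\zeta^2}+\alpha^2\Big(\frac1{\zeta^2}-\frac1{(\zeta+\delta)^2}\Big).
$$

For both kinds of site, $F''$ is nonincreasing, and on $|y|\le B$ we have

$$
|F'|\le\frac{2B}\zeta,\qquad(F')^2\le2B^2F'',\qquad F''\ge\frac\theta{(1+B)^2}. \tag{12}
$$

For a wall, $|F'|\le\sqrt\beta\,(1+\zeta^{-1})+\zeta^{-1}$ everywhere. By (11) and Lemma 6(a), all sites satisfy $\mathbb E_\mu|F_j'|\le e^{O(\ell)}$. So Lemma 3 applies. Since $\mathbb E_\mu\nabla V=0$, we also have $|\mathsf b|\le\sum_j\mathbb E_\mu|F_j'|\le e^{O(\ell)}$.

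**Step 3: a good event.** Consider the exact stationary process (3) on $[0,T]$. Declare a failure at the first time that some $|y_j|>B$, some $|\nu_j\cdot v|>B$, or a jump uses $|\eta|>B$. Let $\vartheta$ be the piecewise linear function that equals $0$ on $[-B+1,B-1]$ and $1$ outside $[-B,B]$. We bound the supremum of $\vartheta$ along a path by its initial value plus its variation.

The path $y_j$ is continuous, with derivative $\nu_j\cdot v$. So its exit probability is at most $(1+T)\,\mu(|y_j|>B-1)$. By admissibility, $|y_j|>B-1$ implies $|z_j-\bar z_j|>(\ell+1)\bar r_j$. By (5) and (11), the exit probability is negligible.

For the velocity, let $A=\{|\nu_j\cdot v|>B-1\}$, so that $\mu(A)\le e^{-\ell^2}$. The flow contributes expected variation at most $T|\mathsf b|\,\mu(A)$. By Appendix A.1, the expected number of jumps landing in $A$ is

$$
T\mu(\mathbb 1_A\,\lambda\circ\Theta)\le Te^{O(\ell)}\mu(A)^{1/2}.
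$$

Likewise, the expected number of jumps with $|\eta|>B$ is at most $Te^{O(\ell)}e^{-\ell^2}$. All these quantities are negligible.

**Step 4: simulation and work.** Before failure, $|\dot\zeta_j|\le B$. Between consecutive visits to $j$, we therefore have $\zeta^0/2\le\zeta_j\le3\zeta^0/2$. By (12), $|\chi_j\omega_j|\le8B^2/\zeta^0$ whenever $|\eta|\le B$. So Algorithm 1 is a valid thinning of the jumps with $|\eta|\le B$, and it can be coupled to agree with the exact process until failure.

Proposals at site $j$ occur at rate at most $12B^2/\zeta_j$. Each interval that ends without a proposal adds at least $1/(3B)$ to $\int dt/\zeta_j$. By stationarity and (11), the expected number of visits before failure is at most $Cn(1+TB^2\ell)$. Each refreshment costs $O(\sigma n)$, and their expected number is $50B^2\ell$. Since $T=\ell^{O(1)}\theta^{-1/2}$, the bound on the work follows.

**Step 5: mixing.** Fix a small $\epsilon>0$, and let $A_j=\{y\le B:\zeta_j(y)\ge\epsilon\}$. Extend $F_j$ from $A_j$ to a $C^2$ function $\tilde F_j$ on $\mathbb R$ whose second derivative is constant on each side of $A_j$. Let $\tilde\chi_j(y)$ be the value of $F_j'$ at the point of $A_j\cap[-B,B]$ nearest to $y$. By (12) and the monotonicity of $F_j''$, we have everywhere

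$$
\tilde F_j''\ge\theta/(1+B)^2,\qquad\tilde\chi_j^2\le2B^2\tilde F_j''.
$$

Theorem 4 therefore applies, with $\Lambda=2B^2$, to $\tilde V=f\cdot X+\sum_j\tilde F_j(y_j)$ and the $\tilde\chi_j$. The resulting process contracts $L^2$ distances to equilibrium by the factor $5e^{-\ell}$ in time $T$.

The two potentials and the two processes agree on

$$
\mathcal W_\epsilon=\{|y_j|\le B\text{ and }\zeta_j\ge\epsilon\text{ for all }j\}.
$$

Paths of the original process stay at positive distance from the walls on $[0,T]$. So, by Step 3, the probability of leaving $\mathcal W_\epsilon$ is negligible once $\epsilon$ is small enough.

As $\epsilon\downarrow0$, $\tilde V$ increases to a function that is at least $V$, where $V=+\infty$ outside $K$. Thus $\lim\int e^{-\tilde V}\le\int e^{-V}$. Let $\tilde\pi\propto e^{-\tilde V}$. For small $\epsilon$, we get $\pi^\delta\le2\tilde\pi$ on $\mathcal W_\epsilon$, and $\tilde\pi$ is within negligible distance of $\pi^\delta$.

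The initial law from Step 1, restricted to $\mathcal W_\epsilon$, has density at most $4e^2$ with respect to $\tilde\pi$. Its image at time $T$ is therefore within negligible distance of $\tilde\pi$, and hence of $\pi_\gamma$. Take $X'$ from a maximal coupling with the output, and declare a failure at time $T$ if they differ. ∎

### C.4 Proof of Lemma 9

(a) The function $W$ is self-concordant. So $O(\ell)$ Newton steps, with approximate solves, reduce the Newton decrement below $1/\gamma_0$ (Nesterov, 2004). All slacks stay within a constant factor of their initial values.

Richardson iteration preconditioned by a frame applies, in $n\ell^{O(1)}$ operations, a symmetric linear operator within relative error $e^{-O(\ell)}$ of $G(r)^{-1}$. We use it for the Newton steps. Applying it to $\sum_jg_ja_j/r_j$, with independent standard Gaussians $g_j$, also produces the Gaussian draws with negligible error.

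Put $\xi=(\gamma_0\nabla^2W(X_0))^{1/2}(X-X_0)$, $\mathcal U(\xi)=\gamma_0(W(X)-W(X_0))$, and $\rho=10\sqrt{n\ell}$. For $|u|\le1/2$ we have $|u-\log(1+u)-u^2/2|\le|u|^3$. Hence, on $|\xi|\le\rho$,

$$
\big|\mathcal U(\xi)-|\xi|^2/2\big|\le2\rho^3/\sqrt{\gamma_0}\le e^{-\ell}.
$$

By convexity, $\mathcal U(\xi)\ge\rho|\xi|/3$ outside this ball. The integral of $e^{-\mathcal U}$ over the outside, divided by the Gaussian normalising constant, is at most $e^{-\rho^2/6}(6\sqrt{ed}/\rho)^d\le e^{-\ell}$. The same bound holds for the Gaussian itself. This proves (a).

(b) Write $\gamma=\gamma_J$ and $\Omega=\prod_{\text{walls}}(c_j/z_j)^\gamma$. The lifted target is proportional to $\Omega\,\pi_\gamma$. By Jensen's inequality and admissibility, $\mathbb E\Omega\ge2^{-\gamma m}\ge1/2$.

Let $q=1/(2\gamma m)$, so that $q\ge\ell$. The arithmetic–geometric mean inequality and Lemma 6(b) give

$$
\mathbb E\,\Omega^q\le\frac1m\sum_{\text{walls}}\mathbb E\,(c_j/z_j)^{1/2}\le\sqrt{3/2}\;\mathbb EE^{-1/2}<3 .
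$$

So $\mathbb E(\Omega-e)_+\le3e^{1-\ell}$. An accepted particle has law proportional to $\min(\Omega,e)\,\pi_\gamma$, which is within negligible distance of the lifted target. Each particle is accepted with probability at least $1/8$, so the probability that none is accepted is negligible. ∎
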